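\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\res}[1]{\ket{\overline{#1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diag}{\mathrm{diag}}

\title{Breaking the Square-Root Barrier for Interactive Coding with Qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rate at which classical interactive protocols can be simulated over a channel that corrupts each transmission with a small probability $\eps$. When the parties take turns sending single bits, the best known rate is $1-O(\sqrt{\eps})$, over classical and quantum channels alike, and Haeupler conjectured that no classical scheme does better. Smaller losses have been achieved only by restricting the protocol, for instance to long messages, or by making errors visible through feedback or erasures.

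We show that neither concession is needed if the channel carries qubits. Every protocol whose messages have a common length, even a single bit, can be simulated over the depolarizing channel at rate $1-\Ot(\eps^{2/3})$, with a fixed order of speaking and no prior entanglement. Combined with a lower bound of Kol and Raz, this gives a polynomial separation between the rate losses of classical and quantum interactive coding over the same channel. For one-way communication over that channel, quantum coding is known to give no advantage at all.

The main ingredient is a quantum test that detects an error within $\Ot(w)$ rounds and, while no error occurs, uses only an $\Ot(1/w^2)$ fraction of the channel. Periodic checksums use a $1/w$ fraction.
\end{abstract}

\section{Introduction}

We ask how much redundancy it takes to hold a classical conversation over a slightly noisy channel, and how the answer changes when the channel carries qubits in place of bits.

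\subsection{One-Way Communication}

The binary symmetric channel (BSC) flips each bit independently with probability $p$. Shannon proved that its capacity is $1-H(p)$, where $H$ is the binary entropy function.

Its quantum counterpart is the \emph{depolarizing channel}, which applies each of the three Pauli errors to a qubit with probability $\eps/3$. If the sender transmits only $\ket0$ or $\ket1$ and the receiver measures on arrival, this channel is a BSC with $p=2\eps/3$. We call such a use of the channel \emph{classical}. King~\cite{King03} proved that no other use is better for sending a one-way classical message: the capacity is exactly $1-H(2\eps/3)$. The one-way rate loss is thus $\widetilde\Theta(\eps)$, with bits or with qubits.

\subsection{Interactive Communication}

In an interactive protocol each message depends on the earlier ones. Messages cannot be collected into long codewords, and one unnoticed error makes everything after it worthless. Schulman~\cite{Sch92,Sch96} showed that every protocol can nevertheless be simulated over a noisy channel at a constant rate. Since then, a central question has been how fast the best rate tends to $1$ as the noise vanishes.

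\subsection{Communication Rates of Interactive Coding Schemes}\label{sec:rates}

Kol and Raz~\cite{KR13} showed that the loss can be far larger than in one-way communication. For large $\ell$ they consider pointer jumping with $\ell$-bit messages over a BSC with $p=\Theta(\log\ell/\ell^2)$. They prove that every scheme with a fixed order of speaking has rate at most $1-\Omega(\sqrt{H(p)})$.

For protocols that alternate single bits, Haeupler~\cite{Hae14} achieved rate $1-O(\sqrt\eps)$ and conjectured that this is optimal. His reasoning is as follows. Checking for errors once every $w$ rounds costs a $1/w$ fraction of the channel, and each error then wastes about $w$ rounds. The loss is
\begin{equation}\label{eq:classical}
\min_w\;\bigl(\eps w+1/w\bigr)=\Theta(\sqrt\eps).
\end{equation}
Leung, Nayak, Shayeghi, Touchette, Yao and Yu~\cite{LNSTYY18} obtained the same rate for quantum protocols over quantum channels. To our knowledge no better rate is known over a qubit channel, even when the protocol to be simulated is classical.

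There are two known ways to get below $\sqrt\eps$. One is to restrict the protocol. Haeupler and Velingker~\cite{HV17} achieve loss $\Theta(H(\eps))$ when the average message length is $\mathrm{poly}(1/\eps)$, and Ben-Yishai, Kim, Oshman and Shayevitz~\cite{BKOS20} reach the Shannon capacity for certain finite-state protocols. The other is to make errors visible. Gelles and Haeupler~\cite{GH15} achieve loss $O(H(\eps))$ over erasure channels and channels with feedback. Neither approach applies to the situation behind~\eqref{eq:classical}, in which the protocol is fully interactive and errors are silent.

\subsection{Results}

We break the $\sqrt\eps$ barrier in that situation, using qubits. Call a protocol \emph{$\ell$-alternating} if the parties take turns sending $\ell$-bit messages. Call a qubit channel \emph{$\eps$-noisy} if it applies a Pauli error to each qubit independently with probability at most $\eps$. The depolarizing channel is an example.

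\begin{theorem}\label{thm:main}
Let $\eps>0$ be smaller than an absolute constant, let $\ell\ge1$, and let $n$ be sufficiently large in terms of $\eps$ and $\ell$. Every $\ell$-alternating classical protocol with $n$ bits can be simulated over an $\eps$-noisy qubit channel, with failure probability at most $1/n$, at rate
\[
1-O\bigl(\eps^{2/3}\,\mathrm{polylog}(1/\eps)\bigr).
\]
The hidden constants do not depend on $\ell$. The order of speaking is fixed in advance, and the parties start with no shared entanglement or randomness.
\end{theorem}

The case $\ell=1$ is the setting of Haeupler's conjecture. The rate counts every transmitted qubit, including those that distribute entanglement. With this accounting, rate $1$ cannot be exceeded even without noise (Lemma~\ref{lem:one}). The theorem also covers the hard protocol of Kol and Raz, so it gives an unconditional separation.

\begin{corollary}\label{cor:sep}
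There are arbitrarily small $\eps>0$ for which some classical protocols have the following property over the depolarizing channel with parameter $\eps$. Among schemes with a fixed order of speaking, every scheme that uses the channel classically has rate loss $\Omega(\sqrt{\eps\log(1/\eps)})$, while some quantum scheme has rate loss $\Ot(\eps^{2/3})$.
\end{corollary}

\begin{proof}
Take $\ell$ and $p$ as in the theorem of Kol and Raz stated in Section~\ref{sec:rates}, put $\eps=3p/2$, and apply Theorem~\ref{thm:main}.
\end{proof}

In view of King's theorem, this is an advantage that has no analogue in one-way communication over the same channel.

Several questions remain open. We do not prove that the exponent $2/3$ is optimal. We treat independent errors and not adversarial ones, and we do not address computational efficiency. Finally, the simulated protocol is classical, so our result does not contradict the conjecture of~\cite{LNSTYY18} that $\sqrt\eps$ is the right loss for quantum protocols.

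\subsection{Further Related Works}

Interactive coding over quantum channels was introduced by Brassard, Nayak, Tapp, Touchette and Unger~\cite{BNTTU14}. Recycling entanglement in order to approach rate $1$ is an idea of~\cite{LNSTYY18}. On the classical side, Ben-Yishai, Kim, Ordentlich and Shayevitz~\cite{BKOrS19} give lower bounds on the capacity at all noise levels. Efremenko, Kol, Paramonov and Saxena~\cite{EKPS23} show that, over large alphabets, irregular orders of speaking force a constant loss.

Our scheme combines several known ideas.
\begin{itemize}
\item The pattern of running the protocol, checking, and backtracking comes from~\cite{Sch92,KR13,Hae14}. Reserving a rare string as a signal is a standard device, used in a similar way in~\cite{GH15}.
\item Data is sent by Harrow's coherent version~\cite{Har04} of superdense coding~\cite{BW92}.
\item The single-qubit process of Section~\ref{sec:warmup} is a relative of interaction-free measurement~\cite{EV93,KWHZK95}. Its cost is an instance of Las Vegas query complexity~\cite{BY23}.
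\item The reservoir of Section~\ref{sec:reservoir} is an embezzling state~\cite{vDH03} of the kind used by Leung, Toner and Watrous~\cite{LTW13}. Its repeated use resembles \AA berg's catalytic coherence~\cite{Abe14}.
\end{itemize}
What is new is a way to run such a test over a channel that is already used at full rate, and to keep it working under noise.

\section{Preliminaries}

In an $\ell$-alternating protocol Alice speaks first. Each bit is a function of the speaker's input and of the preceding bits; private coins count as part of the input. We extend the protocol with all-zero messages if a simulation runs past its end. A \emph{period} consists of one message of each party, that is, $2\ell$ bits.

A string is \emph{consistent} for a party if each bit that this party would speak in it is the bit its strategy prescribes. A string that is consistent for both parties is a prefix of the true transcript.

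Logarithms are base $2$. The notation $\Ot(\cdot)$ hides absolute constants and powers of $\log(1/\eps)$, while $O_\eps(\cdot)$ and $\Omega_\eps(\cdot)$ may depend on $\eps$ and $\ell$. Throughout, $\eps$ is smaller than a suitable absolute constant.

\subsection{Communication Channels}

In each \emph{round} one party sends one qubit, and the sender of each round is fixed in advance. The channel applies $X^aZ^b$ to the qubit. The pairs $(a,b)\in\{0,1\}^2$ are independent and identically distributed, and $\Pr[(a,b)\ne(0,0)]\le\eps$. A round with $(a,b)\neq(0,0)$ is \emph{hit}. Local operations and memory are noiseless.

A scheme \emph{simulates} a protocol with failure probability $\eta$ if, on every input, both parties output the true transcript with probability at least $1-\eta$. If the protocol has $n$ bits and the scheme has $N$ rounds, the \emph{rate} is $n/N$.

The following standard bound shows that $1$ is the right benchmark. \emph{Pointer jumping} is the protocol in which the inputs are arbitrary strategies.

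\begin{lemma}\label{lem:one}
A scheme that simulates $n$-bit pointer jumping with failure probability $\eta$ has at least $(1-2\eta)n-2$ rounds.
\end{lemma}

\begin{proof}
For uniform inputs the transcript is uniform. Fix channel errors for which the average failure probability is at most $\eta$. Let each party create its input by copying a uniform superposition, and defer all measurements. The joint state is then pure, starts as a product, and gains at most one unit of entanglement entropy per round. By Holevo's bound, the mutual information of the two outputs is at most $N$. By Fano's inequality it is at least $n-2(1+\eta n)$.
\end{proof}

\subsection{Standard Subroutines}

An \emph{EPR pair} is the state $\Phi=(\ket{00}+\ket{11})/\sqrt2$, with one qubit held by each party. The \emph{Bell weight} of a collection of qubit pairs is the observable that counts, in the Bell basis, how many of them are not in state $\Phi$.

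\begin{fact}\label{fact:msg}
An $r$-bit classical message can be sent in $O(r)$ rounds with failure probability $2^{-r}$.
\end{fact}

This follows by using any asymptotically good binary code.

\begin{fact}\label{fact:lcp}
If each party holds a string of length at most $N$, then in $O(\log^2N)$ rounds both can learn the length of the longest common prefix, with failure probability $N^{-5}$.
\end{fact}

For this, do a binary search, comparing prefixes by $O(\log N)$-bit polynomial fingerprints sent with Fact~\ref{fact:msg}.

\begin{fact}[\cite{BDSW96,CRSS97}]\label{fact:purify}
For $1\le\tau\le m/100$ there is an $r=O(\tau\log(m/\tau))$ with the following property. Using one $r$-bit classical message, the parties can turn any state of $m$ pairs that is supported on Bell weight at most $\tau$ into $m-r$ perfect EPR pairs. This holds even if the pairs are entangled with other registers.
\end{fact}

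This is one-way entanglement purification with a stabilizer code that meets the quantum Gilbert--Varshamov bound.

\begin{fact}\label{fact:make}
The parties can create $r$ EPR pairs in $O(r)$ rounds, up to an error $2^{-\Omega_\eps(r)}$ in trace distance.
\end{fact}

Alice sends halves of $2r$ pairs. By a Chernoff bound at most $4\eps r$ of them are hit, and Fact~\ref{fact:purify} applies.

\section{Data Slots and Side Slots}\label{sec:slots}

With the help of one EPR pair, a round can copy two qubits in the computational basis.

\begin{lemma}[\cite{Har04}]\label{lem:cobit}
One EPR pair and one round with error $X^aZ^b$ implement the isometry
\[
\ket{x,y}_{\mathrm{sender}}\;\longmapsto\;(-1)^{bx}\,\ket{x,y}_{\mathrm{sender}}\ket{x\oplus a,\,y\oplus b}_{\mathrm{receiver}}.
\]
\end{lemma}

\begin{proof}
Controlled on her two qubits, the sender applies $X^xZ^y$ to her half of the pair, and then sends it. The receiver applies the unitary that maps each Bell state $(X^xZ^y\otimes I)\Phi$ to $\ket{x,y}$. Now use $X^aZ^bX^xZ^y=(-1)^{bx}X^{x\oplus a}Z^{y\oplus b}$.
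\end{proof}

We say that such a round has two \emph{slots}. A slot copies one qubit and so produces a pair. A hit acts as a Pauli operator on the two pairs of its own round.

A slot that is fed $\ket0$ or $\ket1$ delivers a classical bit. A slot that is fed $\ket+=(\ket0+\ket1)/\sqrt2$ produces an EPR pair. We will make half of all slots \emph{data slots}, which carry the protocol, and the other half \emph{side slots}. If every side slot is fed $\ket+$, then $L$ rounds deliver $L$ bits and return the $L$ EPR pairs that they used.

This gains nothing yet. But the side slots can now be put to other uses without delaying the conversation, at a price equal to the number of EPR pairs they fail to return.

\section{Warmup: A Test That Is Cheap When It Passes}\label{sec:warmup}

Suppose the parties want to compare two bits, and let $g=1$ if the bits differ and $g=0$ otherwise. Alice holds a qubit, the \emph{probe}. Imagine that they can multiply its $\ket1$ component by a sign that depends on $g$, at a cost proportional to the squared amplitude of that component. The next lemma shows that they can then learn $g$ in $w$ steps, at total cost $O(1/w)$ if $g=0$. It allows for a small unknown phase $\phi$, which our implementation will introduce.

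Let $\theta=\pi/(2w)$, and let $R=\left(\begin{smallmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:probe}
Let $|\phi|\le1/(2w)$. Start from $\ket0$ and repeat the following $w$ times: apply $R$, and then apply $\diag(1,(-1)^{g+1}e^{-i\phi})$.
\begin{enumerate}
\item If $g=1$, a final measurement gives $0$ with probability at most $1/4$.
\item If $g=0$, the amplitude of $\ket1$ has modulus at most $3\theta$ at all times.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=\diag(1,e^{-i\phi})$, so that $\|D-I\|\le|\phi|$. Also $\|R-I\|\le\theta$.

If $g=1$, then $\|(DR)^w-R^w\|\le w|\phi|\le1/2$, and $R^w\ket0=\ket1$.

If $g=0$, one repetition is $DZR$. Since $Z$ commutes with $D$ and $ZRZ=R^{-1}$, we have $(DZR)^2=DR^{-1}DR$. Therefore
\[
\|(DZR)^2-D^2\|=\|DR-RD\|=\|(D-I)(R-I)-(R-I)(D-I)\|\le2\theta|\phi|.
\]
For $2s\le w$ this gives $\|(DZR)^{2s}-D^{2s}\|\le2s\theta|\phi|\le\theta/2$. As $D^{2s}\ket0=\ket0$, the amplitude of $\ket1$ has modulus at most $\theta/2$ after any even number of repetitions. Each of the next two rotations adds at most $\theta$.
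\end{proof}

\section{Conceptual Challenges and Key Ideas}

This section is informal. Suppose the parties keep comparing checksums of their transcripts with the test above, at a few rounds per step. While all is well, they pay about $\theta^2\approx1/w^2$ per round. An error is noticed after about $w$ rounds. In place of~\eqref{eq:classical} we may hope for a loss of
\[
\min_w\;\bigl(\eps w+1/w^2\bigr)=\Theta(\eps^{2/3}).
\]
The difficulty is that the test works by interference. Nothing may record whether the probe was $\ket0$ or $\ket1$ in a given step. There are three ways in which such a record could arise.

First, if the $\ket1$ branch interrupted the conversation to talk to Bob, the length of the transcript would be a record. This is why the test runs in the \textbf{side slots}, while the data flows identically in both branches. It is also where we use that the protocol is classical, since a qubit of a quantum protocol would fill both slots.

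Second, Bob must find out which branch he is in, and must then forget it. Alice signals the $\ket1$ branch by sending an all-zero block in place of a uniform superposition. Bob forgets by applying a Hadamard gate to his flag and copying it back. After a phase correction this produces an EPR pair in both branches, so \textbf{forgetting is free}.

Third, the all-zero block produces no entanglement, so the number of EPR pairs would be a record. The parties therefore replace the missing pairs from a \textbf{reservoir} whose level is in superposition. If the level is spread over $\Ot(w)$ values, a test barely disturbs it.

The reservoir takes $\Ot(w)$ rounds to set up, so it must serve about $w^3$ rounds, and it cannot be protected from noise at an affordable cost. However, an error damages it only if it strikes the $\ket1$ branch. That branch has weight $O(1/w^2)$ unless another error is being detected at the time. For $w=\eps^{-1/3}$, a stretch of $w^3$ rounds contains about one error, and the reservoir survives with probability $1-\Ot(1/w^2)$. This is just what we can afford.

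\section{Main Result: Interactive Coding at Rate $1-\Ot(\eps^{2/3})$}

Until Section~\ref{sec:outer} we assume that $\ell\le1/\eps$. Longer messages are handled there by ordinary block codes.

\subsection{High-Level Description of Coding Scheme}

The basic unit of the scheme is a \emph{frame} of $\Ot(1/\eps)$ rounds. A frame borrows perfect EPR pairs from a stock and returns the same number of pairs, a few of which may be spoiled. During a frame each party appends a string, its \emph{frame transcript}, to the transcript it already holds.

A frame begins by setting up a reservoir. The rest of it is divided into \emph{windows} of $\Ot(w)$ rounds, all of which use Lemma~\ref{lem:cobit}. In each window the data slots continue the protocol, and the side slots run one \emph{check}. A check that raises an \emph{alarm} triggers a repair.

Frames occasionally fail. An outer layer, described in Section~\ref{sec:outer}, removes the effects of failed frames and purifies the returned pairs.

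\subsection{Parameters}

We set
\[
w=\lceil\eps^{-1/3}\rceil,\qquad \lambda=\lceil\log(1/\eps)\rceil,\qquad k=4\lambda,\qquad W=12(k+1)(2\lambda w+1).
\]
Note that $\eps=\Theta(w^{-3})$, $W=\Ot(w)$ and $2^{-k/2}\le\eps^2$.

Every window has between $W$ and $3W$ rounds. The windows of a frame have $L$ rounds in total, where $w^2W\le L\le3w^2W$, and their number is $M\le L/W\le3w^2$. A check has $2\lambda w$ \emph{steps}, so a frame has $J=2\lambda wM$ steps.

\subsection{The Reservoir}\label{sec:reservoir}

Let $u=13w$ and $\Delta=\lambda(u-1)$. Write
\[
\Bigl(\frac{1+z+\dots+z^{u-1}}{u}\Bigr)^{\lambda}=\sum_{j=0}^{\Delta}a_jz^j,
\]
and let $(\psi_j)$ be the unit vector proportional to $(a_j)$. Put $\widehat\psi(\phi)=\sum_j\psi_je^{ij\phi}$.

\begin{lemma}\label{lem:angle}
A random angle $\phi\in[-\pi,\pi]$ with density $|\widehat\psi(\phi)|^2/2\pi$ satisfies $|\phi|\le1/(2w)$ except with probability $\eps$.
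\end{lemma}

\begin{proof}
For $1/(2w)\le|\phi|\le\pi$,
\[
\Bigl|\frac1u\sum_{j<u}e^{ij\phi}\Bigr|\le\frac{1}{u\sin(|\phi|/2)}\le\frac{\pi}{u|\phi|}\le\frac12 .
\]
Hence $|\sum_ja_je^{ij\phi}|\le2^{-\lambda}\le\eps$. The $a_j$ sum to $1$, so $\sum_ja_j^2\ge1/(\Delta+1)$. Thus $|\widehat\psi(\phi)|^2\le(\Delta+1)\eps^2\le\eps$ for these angles.
\end{proof}

Each party has a \emph{level} register and $J+\Delta$ \emph{cells} of $k$ qubits each. Let $\res j$ be the state in which both levels equal $j$, the two copies of each of the cells $1,\dots,j$ are in state $\Phi^{\otimes k}$, and all higher cells are zero. The reservoir starts in the state
\[
\sum_{j=0}^{\Delta}\psi_j\res{J+j}.
\]
The cells $1,\dots,J$, which we call the \emph{reserve}, are filled with borrowed pairs. Alice prepares the level registers and the top $\Delta$ cells by herself, and sends Bob his share directly, with no encoding. This \emph{setup} takes $k\Delta+O(\lambda)=\Ot(w)$ rounds.

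A party \emph{draws} into a block of $k$ qubits by swapping the block with the cell indexed by its level, and then decreasing its level by one. We extend this to a unitary in an arbitrary way for levels that are out of range. If $j\ge1$ and both parties draw into all-zero blocks, the effect is
\begin{equation}\label{eq:draw}
\ket{0^k}\ket{0^k}\res j\;\longmapsto\;\Phi^{\otimes k}\res{j-1}.
\end{equation}
There is at most one draw per step, so the reserve never runs out.

\subsection{Sending Data Bits}\label{sec:data}

There are two layouts. In both, a window with $m$ rounds has exactly $m$ data slots, and two data slots in the same round carry consecutive bits of the transcript. A party always computes its next bit from its input and its current transcript. Any side slot with no other assignment is fed $\ket+$.

\paragraph{Short messages ($\ell\le W$).}
The window length is the least multiple of $2\ell$ that is at least $W$, and a frame has $w^2$ windows. Each message gets $\ell$ rounds, which are divided into groups of three and at most two leftover rounds.
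\begin{itemize}
\item In a group, the speaker sends a data slot and a side slot, then the listener sends two side slots, and then the speaker sends two data slots.
\item In a leftover round, the speaker sends a data slot and a side slot.
\end{itemize}
For $\ell=1$ this says that the parties alternate, and that each round has one slot of each kind. For every $\ell$, each party sends a side slot in any six consecutive rounds.

\paragraph{Long messages ($W<\ell\le1/\eps$).}
Each message is cut into \emph{chunks} of between $W$ and $2W$ bits, and a chunk of $m$ bits gets a window of $m$ rounds. The speaker sends the chunk in the first $\lceil m/2\rceil$ rounds. In the remaining rounds the parties alternate, and all slots are side slots. A frame consists of the least number of whole periods that has at least $w^2W$ bits. Since $\ell\le w^3$, this gives $L\le3w^2W$.

\subsection{Control Information}\label{sec:check}

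The \emph{checksum} of a string is the pair formed by the parity of its even-numbered bits and the parity of its odd-numbered bits. It changes if one bit, or two consecutive bits, are flipped. A check compares a checksum $h_A\in\{0,1\}^2$ held by Alice with a checksum $h_B$ held by Bob.

A \emph{run} compares two bits $g_A$ and $g_B$. Alice takes a fresh probe $c$ in state $\ket0$, and the parties perform the following step $w$ times. All conditional actions are controlled unitaries, and nothing is measured during a step.
\begin{enumerate}
\item Alice applies $R$ to $c$.
\item Alice prepares a block of $k$ qubits, in state $\ket{0^k}$ if $c=1$ and in state $\ket+^{\otimes k}$ if $c=0$. She copies it to Bob through $k$ side slots.
\item Bob sets a fresh qubit $f$ to $1$ if his block is $0^k$, and to $0$ otherwise.
\item If $c=1$, Alice draws into her block. If $f=1$, Bob draws into his block.
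\item Bob applies the phase $(-1)^{fg_B}$ and then a Hadamard gate to $f$. He copies $f$ to Alice through one side slot. Call her copy $f'$.
\item Alice applies the phase $(-1)^{c(f'+g_A+1)}$.
\end{enumerate}
After the $w$ steps, Alice measures $c$.

A \emph{check} consists of $\lambda$ runs for each of the two coordinates of $h_A$ and $h_B$. Alice's verdict is \emph{alarm} if any run has outcome $1$. The check ends with an \emph{announcement}. Alice copies one more block to Bob, namely $\ket{0^k}$ for an alarm and $\ket+^{\otimes k}$ otherwise. Bob measures whether his block is $0^k$, and his verdict is alarm if it is.

Each transfer uses the first side slots in the right direction that follow the previous transfer. In the short layout a check takes at most $6(k+1)(2\lambda w+1)=W/2$ rounds. In the long layout it starts after the chunk has been sent and takes at most $W/6$ rounds. In both cases it fits into its window.

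\subsection{Flow of the Protocol and Backtracking}\label{sec:flow}

Each party acts on its own verdict.

\paragraph{Short messages.}
The check in a window compares the checksums that the two frame transcripts had at the start of that window. On an alarm, a party finishes the window and then deletes the last two windows that remain in its frame transcript, or all of them if there are fewer.

\paragraph{Long messages.}
The check in a window compares the checksums of that window's chunk, as sent and as received. After the check, $O(\lambda)$ side slots of the speaker are set aside. On an alarm, the speaker fills them with the check bits of the chunk under a systematic BCH code that corrects two errors. The listener reads them and corrects the chunk.

\medskip
In both layouts, the schedule of rounds does not depend on the execution. Each frame transcript is a whole number of periods, and each party's transcript is always consistent for that party.

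A frame borrows $P=L+kJ$ pairs: one for each round of its windows, and $kJ$ for the reserve. It returns $P$ pairs: the $L$ pairs produced by the side slots, as they are after any draws, and the reserve. The level registers and the top $\Delta$ cells are discarded. Since $W\ge24k\lambda w$, we have $kJ\le L$ and so $P\le2L$.

\subsection{Analysis of Coding Scheme}

The \emph{progress} of a frame is the length of the longest common prefix of the two frame transcripts, rounded down to a whole number of periods. Let $N_0=L+\Ot(w)$ be the number of rounds in a frame, including the setup. Most of the work goes into the following lemma.

\begin{lemma}\label{lem:frame}
There is a $\gamma=\Ot(\eps^{2/3})$ such that the following holds for all inputs and all starting transcripts, equal or not, that consist of whole periods. The expected progress of a frame is at least $(1-\gamma)N_0$, and the expected Bell weight of the returned pairs is at most $\gamma N_0$.
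\end{lemma}

\subsubsection{Sparse Errors and the Ideal Execution}

\begin{definition}
The error pattern of a frame is \emph{sparse} if
\begin{enumerate}
\item at most $K=\lambda^3$ rounds are hit,
\item no round of the setup or of the last window is hit, and
\item no two hit rounds lie in the same window or in adjacent windows.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sparse}
The error pattern is sparse except with probability $\Ot(w^{-2})$.
\end{lemma}

\begin{proof}
The expected number of hits is $O(\lambda^2)$, so the first condition fails with probability at most $\eps$ by a Chernoff bound. The second fails with probability $\Ot(\eps w)$. The third fails with probability at most $6WL\eps^2=\Ot(\eps w)$. Finally, $\eps w=O(w^{-2})$.
\end{proof}

Fix a sparse pattern. We defer all measurements, so that outcomes are written into \emph{record} registers and the \emph{real execution} is a sequence of isometries. While a check is in progress, the data slots and the unassigned side slots act on registers that the check does not change. Each hit acts as a product of Pauli operators on its two slots. We may therefore regard each step and each announcement as one uninterrupted operation.

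The \emph{ideal execution} is obtained by making two replacements. Here $E$ denotes the Pauli operator that the fixed errors apply to the slots of the operation in question.
\begin{itemize}
\item Items 2--6 of each step are replaced by
\begin{equation}\label{eq:ideal}
\ket c\res j\;\longmapsto\;(-1)^{c(g_A+g_B+1)}\,\ket c\res{j-c}\otimes E\,\Phi^{\otimes(k+1)},
\end{equation}
where the last factor is the state of the two blocks and of $(f',f)$.
\item In each announcement, Bob's verdict is set equal to Alice's. The blocks are left in state $E\ket{0^k}\ket{0^k}$ after an alarm and in state $E\,\Phi^{\otimes k}$ otherwise.
\end{itemize}
We call these the \emph{control operations}. Consider the state of the ideal execution just before a control operation. The \emph{excitation} $\alpha$ of the operation is the norm of the part of this state with $c=1$ in the case of a step, or with Alice's verdict equal to alarm in the case of an announcement.

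\begin{lemma}\label{lem:step}
Apply the real and the ideal version of a control operation to the state that the ideal execution has just before it. The results are at distance at most $2\eps^2$ if none of its slots is in a hit round, and at most $2\eps^2+2\alpha$ otherwise.
\end{lemma}

\begin{proof}
Consider a step, and split the state according to $c$. The reservoir is in the span of the states $\res j$ with $j\ge1$.

On the part with $c=0$, the blocks after item 2 are in state $\Phi^{\otimes k}$ with the Pauli errors applied. Bob's block is maximally mixed, so the component in which it equals $0^k$ has relative norm $2^{-k/2}\le\eps^2$. On the remaining component $f=0$, nobody draws, item 5 produces $\Phi$ with the Pauli errors applied, and item 6 does nothing. So the real result differs from~\eqref{eq:ideal} by at most $2\eps^2$.

On the part with $c=1$, suppose first that no slot is hit. Both blocks are $0^k$, so $f=1$ and both parties draw, with the effect~\eqref{eq:draw}. Item 5 leaves $(f',f)$ in state $(-1)^{g_B}(\ket{00}-\ket{11})/\sqrt2$, and item 6 turns this into $(-1)^{g_A+g_B+1}\Phi$. This agrees exactly with~\eqref{eq:ideal}. If a slot is hit, we use only that both maps are isometries, so the distance on this part is at most $2\alpha$.

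An announcement is treated in the same way. Without an alarm, Bob's verdict is wrong only on a component of relative norm $2^{-k/2}$. With an alarm, the two versions agree unless a slot is hit.
\end{proof}

\subsubsection{Behavior of the Ideal Execution}

Call a check \emph{unequal} if $h_A\ne h_B$. Call it a \emph{miss} if it is unequal and raises no alarm.

\begin{lemma}\label{lem:comb}
Consider the ideal execution. Up to and including the first miss, if there is one, there are at most $K$ unequal checks, and none of them uses a hit round. If there is no miss, the frame transcripts are equal at the end, and their length is at least $L-6WA$, where $A$ is the number of alarms.
\end{lemma}

\begin{proof}
The two verdicts always agree in the ideal execution. A hit flips at most two data bits, and if it flips two they are consecutive.

Consider the short layout. We show by induction that, before the first miss, the frame transcripts are equal at the start of each window that contains a hit. Let $i$ be such a window. Its check is not unequal. If the hit flips no data bit, the transcripts stay equal. Otherwise they differ at the end of window $i$ in exactly the flipped positions, since all later bits are delivered as sent. An alarm in window $i$ deletes these positions.

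If window $i$ has no alarm, consider window $i+1$. By sparsity it exists and is not hit, and its check is unequal. Unless that check is a miss, windows $i$ and $i+1$ are deleted. So the transcripts are equal at the start of window $i+2$, which is the earliest window that can contain the next hit. Thus each hit causes at most one unequal check, and that check uses no hit round. Each alarm deletes at most $6W$ bits.

Consider the long layout. A check is unequal only if a hit has flipped bits of its chunk. That hit precedes the check and is the only one in the window. After any alarm, true or false, at most two bits of the BCH codeword have been flipped, so the listener recovers the chunk. No bits are deleted.
\end{proof}

Next we remove the reservoir from the picture. Identify $\res{J+j}$ with the function $e^{ij\phi}$ in $L^2([-\pi,\pi],d\phi/2\pi)$. The initial state of the reservoir becomes $\widehat\psi$, and lowering the level becomes multiplication by $e^{-i\phi}$. The ideal execution does nothing else to the reservoir.

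Its state at any time is therefore $\phi\mapsto\widehat\psi(\phi)\chi_\phi$. Here $\chi_\phi$ is the unit vector obtained by running the ideal execution with each lowering replaced by the scalar $e^{-i\phi}$. So we can compute the probability of any event that does not involve the reservoir by first sampling $\phi$ as in Lemma~\ref{lem:angle} and then running with that scalar.

Given $\phi$ and the earlier records, the probe of each run evolves exactly as in Lemma~\ref{lem:probe}, with $g=g_A\oplus g_B$. Call $\phi$ \emph{good} if $|\phi|\le1/(2w)$. For good $\phi$ we obtain:
\begin{itemize}
\item An unequal check is a miss with probability at most $4^{-\lambda}\le\eps^2$.
\item In any other check, $c=1$ has probability at most $9\theta^2$ at each step, and an alarm has probability at most $18\lambda\theta^2$.
\end{itemize}

\begin{lemma}\label{lem:excite}
In the ideal execution:
\begin{enumerate}
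\item With probability at least $1-2\eps$, the angle $\phi$ is good and there is no miss.
\item The expected number of alarms is $\Ot(1)$.
\item Every control operation that uses a hit round has $\alpha=\Ot(1/w)$.
\item The sum of $\alpha^2$ over all steps is $\Ot(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The angle is bad with probability at most $\eps$. By Lemma~\ref{lem:comb}, the first miss can occur only in one of the first $K$ unequal checks. For a good angle it thus has probability at most $K\eps^2\le\eps$. This proves part 1.

It follows that the expected number of unequal checks is at most $K+2\eps M\le K+1$. The expected number of alarms is then at most $K+1+M(18\lambda\theta^2+\eps)=\Ot(1)$, which is part 2.

By Lemma~\ref{lem:comb}, a check that uses a hit round can be unequal only if there was an earlier miss. So for such a check $\alpha^2\le2\eps+18\lambda\theta^2$, which gives part 3.

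At any step, $\alpha^2$ is at most $\eps+9\theta^2$ plus the probability that the current check is unequal. Summing over the steps gives $J(\eps+9\theta^2)+2\lambda w(K+1)=\Ot(w)$, because $J=\Ot(w^3)$. This is part 4.
\end{proof}

Let the \emph{shortfall} be $L$ minus the progress.

\begin{lemma}\label{lem:idealcost}
In the ideal execution, the shortfall and the Bell weight of the returned pairs both have expectation $\Ot(w)$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:comb} and~\ref{lem:excite}, the expected shortfall is at most $6W\,\E[A]+2\eps L=\Ot(w)$.

Every side slot returns $\Phi$, except for the slots of hit rounds and for $O(\lambda)$ slots per alarm. These contribute at most $2K+O(\lambda)\E[A]=\Ot(1)$ to the expected Bell weight.

It remains to consider the reserve. In the state $\res j$ it has Bell weight at most $k\max\{J-j,0\}\le k(J+\Delta-j)$, and states with different $j$ have orthogonal level registers. The level starts at $J$ or more. By~\eqref{eq:ideal}, each step lowers its expectation by exactly $\alpha^2$. So the reserve contributes at most $k(\Delta+\sum\alpha^2)=\Ot(w)$, by Lemma~\ref{lem:excite}.
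\end{proof}

\subsubsection{Comparison with the Real Execution}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
Fix a sparse pattern. Let $V_1,\dots,V_m$ be the operations of the real execution and $V_1',\dots,V_m'$ those of the ideal one, and let $\xi$ and $\xi'$ be the final states. With $\xi_0$ the common initial state,
\[
\xi-\xi'=\sum_{i}V_m\cdots V_{i+1}\,(V_i-V_i')\,V_{i-1}'\cdots V_1'\,\xi_0 .
\]
The $V_i$ are isometries, and $V_i=V_i'$ except for the $J+M$ control operations. At most $2K$ of those use a hit round. Lemma~\ref{lem:step} and part 3 of Lemma~\ref{lem:excite} give
\[
\|\xi-\xi'\|\le2\eps^2(J+M)+2K\cdot\Ot(1/w)=\Ot(1/w).
\]

Let $\Lambda$ be either the shortfall, which is a function of the records, or the Bell weight of the returned pairs. In both cases $\Lambda$ is a positive semidefinite operator with $\|\Lambda\|\le2L=\Ot(w^3)$. By the triangle inequality and Lemma~\ref{lem:idealcost},
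\[
\|\Lambda^{1/2}\xi\|^2\le2\|\Lambda^{1/2}\xi'\|^2+2\|\Lambda\|\,\|\xi-\xi'\|^2=\Ot(w)+\Ot(w^3)\cdot\Ot(w^{-2})=\Ot(w).
\]
The left side is the expectation of $\Lambda$ in the real execution.

By Lemma~\ref{lem:sparse}, the patterns that are not sparse add at most $\Ot(w^{-2})\cdot2L=\Ot(w)$ to this expectation. Finally, $N_0=L+\Ot(w)$ and $L\ge w^3$. So the lemma holds with $\gamma=\Ot(w^{-2})=\Ot(\eps^{2/3})$.
\end{proof}

\subsubsection{From Frames to the Full Simulation}\label{sec:outer}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\gamma\ge\eps$. Note that $N_0\ge1/\eps$.

If $\ell>1/\eps$, we let a frame be a single period, used classically, with each message protected by a binary code that corrects $O(\eps\ell+\lambda)$ errors. The redundancy is $\Ot(\eps\ell)$ by the Gilbert--Varshamov bound, and a message fails with probability at most $\eps$ by a Chernoff bound. So Lemma~\ref{lem:frame} holds in this case too, with no pairs borrowed, and the purification below is skipped.

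\paragraph{Recovering from failed frames.}
To \emph{reconcile} the strings they have just appended, the parties find their longest common prefix by Fact~\ref{fact:lcp}, round it down to whole periods, and delete the rest.

A \emph{level-$0$ routine} is a frame. A \emph{level-$(j+1)$ routine} runs a level-$j$ routine, reconciles its two outputs, and then runs another level-$j$ routine. Progress is defined for routines as it is for frames. Let $N_j$ be the number of rounds at level $j$. Let $\mu_j$ be the infimum of the expected progress over all inputs and starting transcripts, assuming that every frame gets perfect pairs.

Reconciling fails with probability at most $N_j^{-5}$, and when it succeeds the progress of the two halves adds up. Therefore
\[
N_{j+1}=2N_j+O(\log^2N_j),\qquad \mu_{j+1}\ge2\mu_j-1.
\]
Since $\log N_j\le2j+\log N_0$, we get $N_j\le2^j(N_0+O(\log^2N_0))$ and $\mu_j\ge2^j(\mu_0-1)$. Hence, for every $j$,
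\begin{equation}\label{eq:ratio}
\mu_j/N_j\ge1-\gamma-\Ot(\eps).
\end{equation}

\paragraph{Recycling entanglement.}
Choose $j$ so that $F=2^j$ lies in $[\sqrt n,2\sqrt n)$. The parties first create a stock of $FP$ EPR pairs by Fact~\ref{fact:make}. They then perform $B=\lceil(1+\gamma)n/\mu_j\rceil=\Theta_\eps(\sqrt n)$ \emph{batches}. In a batch they run a level-$j$ routine, giving each of its $F$ frames its own $P$ pairs from the stock. They reconcile its outputs, and then restore the stock as follows.

Imagine measuring the returned pairs in the Bell basis after each frame. This does not affect later frames, which use other pairs. Conditioned on everything earlier, the Bell weight of a frame lies in $[0,2N_0]$ and has expectation at most $\gamma N_0$. By Azuma's inequality, the total weight exceeds $\tau=2\gamma FN_0$ with probability $2^{-\Omega_\eps(\sqrt n)}$.

So, without any measurement, the state at the end of the routine is within distance $2^{-\Omega_\eps(\sqrt n)}$ of a state supported on Bell weight at most $\tau$. The parties apply Fact~\ref{fact:purify} to the $FP=\Theta(FN_0)$ returned pairs, with $r=\Theta(\gamma\log(1/\gamma)FN_0)$. They send its message by Fact~\ref{fact:msg} and replace the $r$ lost pairs by Fact~\ref{fact:make}. This takes $O(r)=\Ot(\gamma)N_j$ rounds, and it restores a perfect stock up to an error $2^{-\Omega_\eps(\sqrt n)}$ in trace distance.

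\paragraph{Correctness and rate.}
Except with probability $B\bigl(N_j^{-5}+2^{-\Omega_\eps(\sqrt n)}\bigr)=o(1/n)$, the scheme behaves as if every batch had a perfect stock and ended with a correct reconciliation. In that case the parties hold the same transcript after each batch. It is consistent for both, so it is a prefix of the true transcript.

Each batch extends this prefix by an amount in $[0,N_j]$ whose conditional expectation is at least $\mu_j$. By Azuma's inequality, its final length is at least $n$ except with probability $2^{-\Omega_\eps(\sqrt n)}$. The parties output its first $n$ bits, and the total failure probability is at most $1/n$ for large $n$.

By~\eqref{eq:ratio}, the number of rounds is
\[
O(FP)+B\bigl(N_j(1+\Ot(\gamma))+O_\eps(\log^2n)\bigr)=n\bigl(1+\Ot(\eps^{2/3})\bigr)+O_\eps(\sqrt n\log^2n).
\]
The last term is at most $\eps n$ for large $n$. Every subroutine has a fixed length and a fixed order of speaking, and none uses entanglement or shared randomness other than the stock created above.
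\end{proof}

\end{document}
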